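\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\let\phi\varphi
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\H{{\mathbb H}}
\def\L{{\mathcal L}}
\def\M{{\mathcal M}}
\def\OO{{\mathcal O}}
\def\bG{{\mathbf G}}
\def\comm{\mbox{\rm Comm}}
\def\Aut{\mbox{\rm Aut}}
\def\SL{\mbox{\rm SL}}
\def\PSL{\mbox{\rm PSL}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Commensurators of lattices acting on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a superrigidity theorem for actions on the real line of groups
generated by commensurable cocompact lattices. The proof attaches to an
action a canonical family of harmonic functions, which does not change on
passing to a subgroup of finite index.

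We use this to show that many irreducible lattices with a totally
disconnected factor are not left-orderable. These include the anisotropic
$S$-arithmetic groups with at least two non-compact places, one of them
finite, and the simple groups of Burger and Mozes. We also show that an
action of a closed hyperbolic manifold group on the line has a discrete
commensurator, even when the manifold is arithmetic.
\end{abstract}

\maketitle

\section{Introduction}

A group is {\em left-orderable} if it has a total order which is invariant
under left multiplication. A countable group is left-orderable if and only if
it acts faithfully on $\R$ by orientation preserving homeomorphisms (see
\cite{DNR}). In this paper an {\em action on the line} is always an action by
such homeomorphisms, and a {\em fixed point} is one fixed by the whole group.

Lattices in Lie groups of rank one are often left-orderable. Orientable
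surface groups are, and by Agol's virtual fibring theorem \cite{Ag} so is a
finite index subgroup of every closed hyperbolic $3$-manifold group. In higher
rank the opposite holds. Witte \cite{Wi} ruled out actions on the line for
arithmetic groups of $\Q$-rank at least two, and Lifschitz and Morris
\cite{LM} did so for further groups with unipotent elements, among them the
finite index subgroups of $\SL_2(\Z[1/p])$. Finally Deroin and Hurtado
\cite{DH} proved that no irreducible lattice in a connected real semisimple
Lie group with finite centre and real rank at least two is left-orderable.

This leaves the corresponding problem for irreducible lattices in products
with a {\em totally disconnected} factor, such as $S$-arithmetic groups and
lattices in products of trees. If the real factors have total rank at least
two, an $S$-arithmetic group contains a lattice to which \cite{DH} applies.
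But a cocompact lattice in $\PSL_2({\mathbb C})\times\PSL_2(\Q_p)$, say,
has no unipotent elements, and the Kleinian lattices inside it are virtually
left-orderable. To our knowledge the problem has remained open for these
groups, and for the torsion-free simple groups of Burger and Mozes \cite{BM}.
Rigidity theorems for actions on the circle (\cite{Gh}, \cite{BMo}, \cite{Bu})
do not help, since they allow a finite orbit.

Two subgroups are {\em commensurable} if their intersection has finite index
in each. The {\em commensurator} $\comm(\Gamma)$ of a lattice $\Gamma$ in $G$
consists of the $g\in G$ for which $g\Gamma g^{-1}$ is commensurable with
$\Gamma$. An irreducible lattice in $G_1\times G_2$, with $G_2$ totally
disconnected, projects to a dense subgroup of the commensurator of a lattice
in $G_1$. So the problem can be treated as one about commensurators.

This paper solves the problem for cocompact lattices. We show that if a dense
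subgroup of $G$ is generated by commensurable cocompact lattices, and acts on
the line without a fixed point, then the action of each of these lattices
extends, up to semiconjugacy, to a continuous action of $G$ (Theorem
\ref{extension}). Hence a cocompact lattice with dense projections in
$G_1\times G_2$ has {\em no} non-trivial action on the line, provided that
both factors are generated by compact subgroups and one is totally
disconnected (Theorem \ref{products}). Together with \cite{DH}, this shows
that an anisotropic $S$-arithmetic group with two or more non-compact places
is never left-orderable. For a cocompact lattice in a product of two trees, a
non-trivial action exists if and only if the lattice maps onto $\Z$.

Our main tool is a {\em height function}, a coordinate on the line which
depends harmonically on a point of $G$. For symmetric random walks on a
finitely generated group, such coordinates were constructed and shown to be
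unique by Deroin, Kleptsyn, Navas and Parwani \cite{DKNP}, and they play an
important part in \cite{DH}. We need a version for a random walk on $G$
itself, so that the same walk serves for every lattice, and we prove it from
the beginning. The area identity in Section 5 is taken from \cite{DKNP}. The
last step is to read off the commensurator from the symmetry group of a
canonical structure. This technique is used with tilings by Goodman, Heard
and Hodgson \cite{GHH}, and with harmonic maps in Margulis' approach to
superrigidity (see \cite{GKM}).

Section 2 states the properties of height functions and deduces the extension
theorem. In Section 3 we apply it to lattices in products. Section 4
constructs height functions, and Sections 5 and 6 prove that they are unique.
Section 7 concerns hyperbolic manifolds.

Cocompactness is used throughout, and so is the existence of a commensurated
lattice. In particular we obtain nothing about lattices in a single simple
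$p$-adic group such as $\SL_3(\Q_p)$.

\section{The Extension Criterion}

Let $G$ be a second countable, compactly generated, locally compact group with
a cocompact lattice $\Gamma$. Then $G$ is unimodular and $\Gamma$ is finitely
generated. Choose a finite symmetric generating set $S_0\ni 1$ for $\Gamma$,
and a relatively compact Borel fundamental domain $D$, so that $G$ is the
disjoint union of the sets $\gamma D$. Let $V$ be a compact symmetric
neighbourhood of $1$ which generates $G$ and contains $D^{-1}S_0D$.

Now fix a continuous function $\kappa\ge0$ on $G$, with compact support $W$,
such that $\kappa>0$ on $V$, $\kappa(h^{-1})=\kappa(h)$ and $\int\kappa=1$.
The convolution powers $\kappa_n$ are positive on any given compact set when
$n$ is large. A continuous function $u:G\to\R$ is {\em harmonic} if
\begin{equation}\label{mean}
u(g)=\int u(gh)\kappa(h)\,dh=\int u(y)\kappa(g^{-1}y)\,dy
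\end{equation}
for all $g$. The group $G$ acts on harmonic functions by
$(gu)(y)=u(g^{-1}y)$. We keep the same $\kappa$ when we consider other
lattices.

\begin{lemma}\label{basic}
\begin{enumerate}
\item A non-negative harmonic function which has a zero is identically zero.
A harmonic function invariant under a cocompact lattice is constant.
\item The limit of a monotone sequence of harmonic functions is harmonic or
identically infinite.
\item Let $\Omega\subset G$ be compact. Borel functions which are uniformly
bounded on $\Omega W$ and satisfy {\rm(\ref{mean})} for $g\in\Omega$ are
equicontinuous on $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Equation (\ref{mean}) also holds with $\kappa_n$ in place of $\kappa$. This
gives the first claim of (1), and the second follows on subtracting the
minimum. In (2) we may suppose that the sequence is non-negative and
increasing. By monotone convergence the limit satisfies (\ref{mean}) for every
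$\kappa_n$. If it is finite at one point it is therefore locally integrable,
and then (\ref{mean}) shows that it is finite and continuous. Part (3) follows
from the uniform continuity of $\kappa$.
\end{proof}

Let $\Gamma'$ be any cocompact lattice in $G$, acting on the line without a
fixed point. A {\em height function} for this action is a non-constant
function $F:G\times\R\to\R$ such that
\begin{enumerate}
\item $F(\gamma g,\gamma t)=F(g,t)$ for all $\gamma\in\Gamma'$;
\item $F(\cdot,t)$ is harmonic for each $t$;
\item $F(g,\cdot)$ is non-decreasing and right continuous for each $g$.
\end{enumerate}
The {\em leaves} of $F$ are the harmonic functions
$$(1-\lambda)F(\cdot,t-)+\lambda F(\cdot,t),\qquad t\in\R,\quad
0\le\lambda\le1,$$
where $t-$ denotes the limit from the left. The set $\L_F$ of leaves is
$\Gamma'$-invariant and totally ordered. By Lemma \ref{basic}, distinct leaves
take distinct values at every point.

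The following theorem is proved in Sections 4--6. Recall that an action is
{\em minimal} if all its orbits are dense.

\begin{theorem}\label{height}
\begin{enumerate}
\item Every action of $\Gamma$ on the line without a fixed point has a height
function.
\item For every height function $F$ and every $g\in G$, evaluation at $g$ is
an order preserving bijection $\L_F\to\R$.
\item If $F_1$ and $F_2$ are height functions for the same minimal action of a
cocompact lattice, then $F_2=aF_1+b$ for constants $a>0$ and $b$.
\end{enumerate}
\end{theorem}

Thus the graphs of the leaves partition $G\times\R$. We identify $\L_F$ with
the line by evaluating at $1$.

\begin{lemma}\label{closed}
The symmetry group $\{g\in G\mid g\L_F=\L_F\}$ is closed, and it acts
continuously on the line $\L_F$.
\end{lemma}

\begin{proof}
Suppose that leaves $u_n$ converge pointwise to a function $u$, and let $v$ be
the leaf with $v(1)=u(1)$. If $v_-<v<v_+$ are leaves then $v_-<u_n<v_+$ for
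large $n$, since this holds at $1$. We can choose $v_\pm$ as close to $v$ as we
please at any given point, so $u=v$. Hence $\L_F$ is closed under pointwise
limits. If $g_n\to g$ then $g_n^{\pm1}u\to g^{\pm1}u$ pointwise, so the
symmetry group is closed.

A symmetry $g$ sends the point $u(1)$ to $u(g^{-1})$. This is an increasing
homeomorphism for fixed $g$, and is continuous in $g$ for fixed $u$. It is
therefore jointly continuous.
\end{proof}

We also use a standard dichotomy (see \cite{DNR}). Let a finitely generated
group act on the line without a fixed point. Then either there is a closed
discrete orbit, or there is a closed invariant set $\M\neq\emptyset$, with no
isolated points, which is contained in every non-empty closed invariant set.

A finite orbit on the line is a fixed point, so commensurable groups have the
same fixed points. They also fall into the same case of the dichotomy, and in
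the second case they have the same set $\M$. Indeed, the set $\M$ of a normal
subgroup of finite index is invariant under the whole group, by uniqueness.

One action on the line is {\em semiconjugate} to another if there is a
non-decreasing equivariant map $\R\to\R$, unbounded above and below, from the
first to the second.

\begin{theorem}\label{extension}
Let $\Delta$ be a group generated by subgroups which are all commensurable
with a subgroup $\Gamma<\Delta$. Let $\pi:\Delta\to G$ be a homomorphism with
dense image which maps $\Gamma$, with finite kernel, onto a cocompact lattice.
Suppose that $\Delta$ acts on the line without a fixed point.

Then $G$ has a continuous action on the line, without a fixed point, such that
the given action of $\Gamma$ is semiconjugate to its action through $\pi$. If
$\Gamma$ has no closed discrete orbit, the same is true with $\Delta$ in place
of $\Gamma$.
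\end{theorem}

\begin{proof}
The groups $\Gamma$ and $\Delta$ have the same fixed points, so $\Gamma$ has
none. Finite groups act trivially on the line, so each finite index subgroup
of $\Gamma$ acts through its image in $G$, which is a cocompact lattice. We
choose $\kappa$ for the lattice $\pi(\Gamma)$, and write $\delta g$ for
$\pi(\delta)g$. For $\delta\in\Delta$, the subgroup
$\Gamma_\delta=\Gamma\cap\delta\Gamma\delta^{-1}$ has finite index in $\Gamma$
and in $\delta\Gamma\delta^{-1}$. Note also that
\begin{itemize}
\item[$(*)$] a homomorphism from $\Delta$ to a torsion-free group which is
trivial on $\Gamma$ is trivial,
\end{itemize}
because it has finite image on each of the generating subgroups.

Suppose first that $\Gamma$ has no closed discrete orbit. Its set $\M$ is then
$\Delta$-invariant. Collapse the closure of each complementary interval of
$\M$ to a point. This semiconjugates the action of $\Delta$ to one in which
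every finite index subgroup of $\Gamma$ is minimal, and we work with the new
action.

Let $F$ be a height function for $\Gamma$, and for $\delta\in\Delta$ put
$$F_\delta(g,t)=F(\delta^{-1}g,\delta^{-1}t).$$
Both $F$ and $F_\delta$ are height functions for $\Gamma_\delta$. By Theorem
\ref{height}, $F_\delta=A_\delta\circ F$ for a unique increasing affine map
$A_\delta$ of $\R$. The map $\delta\mapsto A_\delta^{-1}$ is a homomorphism,
trivial on $\Gamma$, so by $(*)$ we have $F_\delta=F$ for all $\delta$.

It follows that $\pi(\Delta)$ preserves $\L_F$. By Lemma \ref{closed} the
whole of $G$ does so, and acts continuously. The map $t\mapsto F(\cdot,t)$ is
the required semiconjugacy for $\Delta$. If $G$ fixed a leaf $u$, then
$\Gamma$ would fix the end point of the half-line
$\{t\mid F(\cdot,t)\le u\}$. So $G$ has no fixed point.

\medskip

Now suppose that $\Gamma$ has a closed discrete orbit. Number its points in
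order by $\Z$, and let $\nu(t)$ be the number of the last point which is at
most $t$. Then $\nu(\gamma t)=\nu(t)+\tau(\gamma)$ for a non-zero homomorphism
$\tau:\Gamma\to\Z$. It is enough to extend $\tau$ to a continuous homomorphism
$G\to\R$, which we do by a familiar argument (compare \cite{Sh}).

There is a harmonic function $u$ with $u(\gamma g)=u(g)+\tau(\gamma)$. To see
this, let $P$ be the averaging operator in (\ref{mean}), and let
$v=\tau(\gamma)$ on $\gamma D$. The function $v(gh)-v(g)$ is defined on
$(\Gamma\backslash G)\times G$, and changes sign under the involution
$(g,h)\mapsto(gh,h^{-1})$, which preserves the measure $\kappa(h)\,dg\,dh$. So
$Pv-v$ has mean zero on $\Gamma\backslash G$. On $L^2(\Gamma\backslash G)$ the
operator $P$ is compact and self-adjoint, and fixes only the constants. Hence
$Pv-v=\psi-P\psi$ for some $\psi$, and we take $u=P(v+\psi)$.

Given $\delta\in\Delta$, choose $\gamma_0\in\Gamma_\delta$ with
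$\tau(\gamma_0)>0$. Then $\gamma_0t>t$ for all $t$, so
$c=\tau(\delta^{-1}\gamma_0\delta)/\tau(\gamma_0)$ is positive. The function
$\nu(\delta^{-1}t)-c\,\nu(t)$ is $\gamma_0$-invariant, hence bounded, and so
$\tau(\delta^{-1}\gamma\delta)=c\,\tau(\gamma)$ for all
$\gamma\in\Gamma_\delta$. Therefore $u(\delta^{-1}g)-c\,u(g)$ is
$\Gamma_\delta$-invariant and harmonic, and hence constant. The number $c$ is a
multiplicative function of $\delta$, so $c=1$ by $(*)$. By density and
continuity, $u(hg)-u(g)$ is independent of $g$ for every $h\in G$. As a
function of $h$ it is the required homomorphism.
\end{proof}

We say that $G$ is {\em generated by compact subgroups} if these generate a
dense subgroup.

\begin{corollary}\label{trivial}
Let $\Delta$, $\Gamma$ and $\pi$ be as in the first two sentences of Theorem
\ref{extension}. If $G$ is generated by compact subgroups, then every action
of $\Delta$ on the line is trivial.
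\end{corollary}

\begin{proof}
Otherwise, restrict the action to a component of the complement of its fixed
point set. Theorem \ref{extension} gives a non-trivial continuous action of
$G$. But each orbit of a compact subgroup has a largest point, which must be
fixed. So compact subgroups act trivially, and then so does $G$.
\end{proof}

Two examples show the limits of these statements.

\subsection{Example: the universal cover of $\PSL_2(\R)$}
This group acts faithfully on the line, by lifting the action on the circle.
It contains arithmetic cocompact lattices, and the lattices commensurable with
one of them generate a dense subgroup, which is left-orderable. There are no
non-trivial compact subgroups, so Corollary \ref{trivial} does not apply.

\subsection{Example: the trefoil group}
The group $\Delta=\langle a,b\mid a^2=b^3\rangle$ acts on the line by lifting
the action of $\PSL_2(\Z)$ on the circle. Take $\Gamma=\langle a\rangle$, and
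let $\pi:\Delta\to G=\Z$ be the abelianization. The hypotheses of Theorem
\ref{extension} hold, and $\Gamma$ has closed discrete orbits. The kernel of
$\pi$ has no fixed point, so the action of $\Delta$ is not semiconjugate to an
action through $\pi$. The condition in the last sentence of the theorem is
therefore needed.

\section{Example: lattices in products}

\begin{theorem}\label{products}
Let $G_1$ and $G_2$ be second countable, compactly generated, locally compact
groups, each generated by compact subgroups, with $G_2$ totally disconnected.
Let $\Lambda<G_1\times G_2$ be a cocompact lattice whose projections to both
factors are dense. Then every action of $\Lambda$ on the line is trivial.
\end{theorem}

\begin{proof}
For each compact open subgroup $U<G_2$, let
$\Gamma_U=\Lambda\cap(G_1\times U)$. This is a cocompact lattice in
$G_1\times U$, so it projects with finite kernel onto a cocompact lattice in
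$G_1$. Any two of the groups $\Gamma_U$ are commensurable.

Let $\Lambda_1$ be the subgroup which they generate. The projection of
$\Gamma_U$ to $G_2$ is dense in $U$, and every compact subgroup of $G_2$ lies
in some $U$. So $\Lambda_1$ has dense projection to $G_2$. Given
$\lambda\in\Lambda$ and $U$, we can therefore find $\lambda_1\in\Lambda_1$
with $\lambda_1^{-1}\lambda\in\Gamma_U$. Hence $\Lambda_1=\Lambda$, and
Corollary \ref{trivial} applies to the projection $\Lambda\to G_1$.
\end{proof}

\subsection{$S$-arithmetic groups}
Let $k$ be a number field and $\bG$ a simply connected, absolutely almost
simple algebraic group which is anisotropic over $k$. Let $S$ be a finite set
of places containing the archimedean ones, and let $T$ be the set of $w\in S$
for which $\bG(k_w)$ is non-compact.

\begin{theorem}\label{arith}
Suppose that $T$ has at least two elements, and let $\Lambda$ have finite
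index in $\bG(\OO_S)$. Then $\Lambda$ is not left-orderable. If $T$ contains a
finite place, then every action of $\Lambda$ on the line is trivial.
\end{theorem}

\begin{proof}
We use three standard facts (see \cite{PR}). First, $\Lambda$ is a cocompact
lattice in $\prod_{w\in T}\bG(k_w)$. Second, by strong approximation,
$\bG(\OO_S)$ has dense image in the product over any proper subset of $T$.
Third, for $w\in T$ the group $\bG(k_w)$ is compactly generated, and each of
its proper normal subgroups is central.

By the third fact, each $\bG(k_w)$ is generated by compact subgroups and has
no proper subgroup of finite index. So the second fact holds for $\Lambda$ as
well. If $v\in T$ is finite, apply Theorem \ref{products} with
$G_2=\bG(k_v)$, and with $G_1$ the product of the other factors. If $T$ has no
finite place, the statement is the theorem of Deroin and Hurtado \cite{DH}.
\end{proof}

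For instance, take a maximal order in the quaternion algebra over $\Q$
ramified at $2$ and $3$. Its group of norm one elements has a surface subgroup
of finite index, which is left-orderable. Once a single prime $p\ge5$ is
inverted, no subgroup of finite index can act non-trivially on the line. The
same conclusion holds for the Hamilton quaternions with two odd primes
inverted.

\subsection{Products of trees}

\begin{theorem}\label{trees}
Let $T_1$ and $T_2$ be locally finite trees, and let $\Lambda$ be a discrete
subgroup of $\Aut(T_1)\times\Aut(T_2)$ acting cocompactly on $T_1\times T_2$.
Then $\Lambda$ has a non-trivial action on the line if and only if it maps
onto $\Z$.
\end{theorem}

\begin{proof}
A map onto $\Z$ gives an action by translations. Suppose that there is no such
map, and subdivide the trees so that no edge is inverted. Since $\Lambda$ maps
onto the fundamental group of the graph $\Lambda\backslash T_i$, this graph is
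a tree, and $\Lambda$ is generated by the stabilizers of vertices of $T_i$
(see \cite{Se}). So the closure $G_i$ of the image of $\Lambda$ in $\Aut(T_i)$
is generated by compact subgroups. It is compactly generated because it acts
cocompactly on $T_i$. Now $\Lambda$ is a cocompact lattice in $G_1\times G_2$
with dense projections, and Theorem \ref{products} applies.
\end{proof}

In particular the finitely presented, torsion-free simple lattices
constructed in \cite{BM} are not left-orderable.

\section{Construction of height functions}

In this section we prove part (1) of Theorem \ref{height}. The idea is to
rescale the probability that a random walk leaves a long interval at the top.

Let $\Gamma$ act on the line without a fixed point. For $s\in\R$ put
$s^+=\max_{\sigma\in S_0}\sigma s$. This is a continuous function of $s$, and
$s^+>s$. So on repeating the operation $s\mapsto s^+$ we tend to $+\infty$.
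Taking the minimum instead, we tend to $-\infty$.

Define a $\Gamma$-invariant function on $G\times\R$ by
$$x(g,t)=\gamma^{-1}t\qquad\mbox{for }g\in\gamma D.$$
Let $\Sigma$ be the finite set of $\sigma\in\Gamma$ such that $\sigma D$ meets
$DW$. A step from $(g,t)$ to $(gh,t)$, with $h\in W$, replaces $x$ by
$\sigma^{-1}x$ for some $\sigma\in\Sigma$. If $h$ is chosen with density
$\kappa$ then every $\sigma\in S_0$ occurs with positive probability, since
$D^{-1}S_0D\subset V$. Choose $R>0$ with $|\sigma^{-1}(0)|\le R$ for all
$\sigma\in\Sigma$. Then a step from $\{x\ge0\}$ lands in $\{x\ge-R\}$, and a
step from $\{x\le0\}$ lands in $\{x\le R\}$.

Let $g_n=gh_1\cdots h_n$, where the $h_i$ are independent with density
$\kappa$. For an integer $N>R$, let $p_N(g,t)$ be the probability that the
sequence $x(g_n,t)$, $n\ge0$, leaves $[-N,N]$ and does so first at the top.
The function $p_N$ is $\Gamma$-invariant. It is non-decreasing in $t$, because
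the sequences for different $t$ stay in the same order. It equals $1$ where
$x>N$. Where $|x|\le N$ it satisfies (\ref{mean}) as a function of $g$, and it
is less than $1$, since the walk may move steadily downwards.

\begin{lemma}
The function $p_N$ is not constant on $\{|x|\le R\}$.
\end{lemma}

\begin{proof}
Suppose that it has constant value $c$ there. Then $c<1$, and $p_N\ge c$ on
$\{x\ge-R\}$ by monotonicity. Take a point with $p_N=c$ and $0\le x\le N$. By
(\ref{mean}), almost every step from it leads to a point with $p_N=c$. In
particular some such step replaces $x$ by $x^+$. Starting from $x=0$ and
repeating, we reach a point with $x>N$ and $p_N=c$, a contradiction.
\end{proof}

We can therefore define $F_N=a_Np_N+b_N$, with $a_N>0$, so that $F_N$ has
infimum $0$ and supremum $1$ on $\{|x|\le R\}$. By invariance and monotonicity
this says that
\begin{equation}\label{normal}
\inf_{y\in D}F_N(y,-R)=0,\qquad\sup_{y\in D}F_N(y,R)=1.
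\end{equation}

\begin{lemma}\label{bounded}
For each $r$ there is a constant $C(r)$ such that $|F_N|\le C(r)$ on
$\{|x|\le r\}$ for all sufficiently large $N$.
\end{lemma}

\begin{proof}
Put $A(s)=\int_DF_N(y,s)\,dy$. For $y\in D$ and $0\le s\le N$, equation
(\ref{mean}) gives
$$F_N(y,s)=\sum_{\sigma\in\Sigma}\int_D
F_N(y',\sigma^{-1}s)\,\kappa(y^{-1}\sigma y')\,dy'.$$
All the integrands are non-negative, as $\sigma^{-1}s\ge-R$. With
$\epsilon=\min_V\kappa$, it follows that
$$\epsilon A(s^+)\le F_N(y,s)\le
(\max\kappa)\sum_{\sigma\in\Sigma}A(\sigma^{-1}s).$$
Let $|D|$ be the measure of $D$. Integrating the first inequality gives
$\epsilon|D|A(s^+)\le A(s)$. Since $A$ is non-decreasing and $A(0)\le|D|$, this
bounds $A(s)$ from above for each $s$, independently of large $N$. The second
inequality then bounds $F_N(y,r)$ from above, uniformly in $y\in D$. The lower
bound is obtained in the same way from $1-F_N$, with the line reversed.
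\end{proof}

\begin{proof}[Proof of Theorem \ref{height}(1)]
Fix $t$ and a compact set $\Omega\subset G$. The function $x(\cdot,t)$ is
bounded on $\Omega W$. So for large $N$ the functions $F_N(\cdot,t)$ are
uniformly bounded on $\Omega W$ and satisfy (\ref{mean}) on $\Omega$. By Lemma
\ref{basic} they are equicontinuous there.

Let $F$ be the limit of the $F_N$ along a non-principal ultrafilter. For each
$t$ the convergence is locally uniform in $g$, so $F(\cdot,t)$ is harmonic and
(\ref{normal}) holds for $F$. Thus $F$ is non-constant, and it is
$\Gamma$-invariant and non-decreasing in $t$. Replacing $F(g,t)$ by its limit
from the right preserves these properties and harmonicity, and gives a height
function.
\end{proof}

\section{Comparing height functions I}

In this section and the next, $\Gamma$ denotes {\em any} cocompact lattice in
$G$ acting on the line without a fixed point, and $D$ is a relatively compact
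Borel fundamental domain for it. We no longer use any relation between $D$ and
$\kappa$. Every $\Gamma$-orbit in the line is unbounded above and below.

We first study a single height function $F$. The values of the leaves at $g$
form an interval, whose upper end point is $\sup_tF(g,t)$. As a function of
$g$ this is $\Gamma$-invariant, so by Lemma \ref{basic} it is a constant $M$,
possibly infinite. It is not attained. For otherwise $F(\cdot,t)\equiv M$ for
all large $t$, and hence for all $t$ by invariance. The same applies to the
lower end point. So there is an open interval $I$ such that evaluation at
every $g$ is an order preserving bijection $\L_F\to I$.

For $g,h\in G$, define an increasing homeomorphism $\phi_{g,h}$ of $I$ by
$$\phi_{g,h}(u(g))=u(gh),\qquad u\in\L_F.$$
Then $\phi_{g,h}(s)$ is continuous in $(g,h,s)$, as we see by enclosing a leaf
between two nearby leaves. We also have
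\begin{equation}\label{cocycle}
\phi_{\gamma g,h}=\phi_{g,h},\qquad
\phi_{gh,h^{-1}}=\phi_{g,h}^{-1},\qquad
\int\phi_{g,h}(s)\kappa_n(h)\,dh=s.
\end{equation}
Write $\E_n$ for the average with respect to the probability measure on
$(\Gamma\backslash G)\times G$ proportional to $\kappa_n(h)\,dg\,dh$. This
measure has compact support and is preserved by $(g,h)\mapsto(gh,h^{-1})$.
Hence
\begin{equation}\label{drift}
\E_n\,\phi_{g,h}(s)=\E_n\,\phi_{g,h}^{-1}(s)=s.
\end{equation}

Following \cite{DKNP}, for $\phi=\phi_{g,h}$ and $c\in I$ consider
$$\Phi_{g,h}(c)=\int_{\phi^{-1}(c)}^{c}(\phi(s)-c)\,ds.$$
This is the area enclosed by the graph of $\phi$ and the horizontal and
vertical lines through $(c,c)$. It is non-negative, and vanishes only if
$\phi(c)=c$.

\begin{lemma}\label{area}
The number $e_n=\E_n\,\Phi_{g,h}(c)$ does not depend on $c$.
\end{lemma}

\begin{proof}
From the identity
$\int_{\phi^{-1}(a)}^{\phi^{-1}(b)}\phi+\int_a^b\phi^{-1}
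=b\phi^{-1}(b)-a\phi^{-1}(a)$ we obtain
$$\Phi_{g,h}(b)-\Phi_{g,h}(a)=\int_a^b\bigl(\phi(s)+\phi^{-1}(s)-2s\bigr)\,ds.$$
The right-hand side has average zero by (\ref{drift}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{height}(2)]
We must show that $I=\R$. Suppose that $I$ has a finite end point. As $c$ tends
to it, so do $\phi(c)$ and $\phi^{-1}(c)$, and
$$\Phi_{g,h}(c)\le|\phi(c)-c|\,|c-\phi^{-1}(c)|\to0.$$
By dominated convergence $e_n=0$ for all $n$. So every $\phi_{g,h}$ is the
identity, and every leaf is a constant function. But then
$F(g,\gamma t)=F(\gamma^{-1}g,t)=F(g,t)$. Since orbits are unbounded and $F$ is
monotone, $F$ is constant, a contradiction.
\end{proof}

\begin{proposition}\label{steps}
There is a constant $L$ such that $|u(y)-u(g)|\le L$ for every leaf $u$, every
$g\in D$ and every $y\in DW$. In particular
$$|F(gh,t)-F(g,t)|\le L\qquad\mbox{for all }g\in G,\ h\in W,\ t\in\R.$$
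\end{proposition}

\begin{proof}
Let $\Omega=\overline DW$, which contains $D$. Choose $n$ and $\epsilon>0$ with
$\kappa_n\ge\epsilon$ on $\overline D{}^{-1}\Omega W$.

If $\phi(c)\ge c+1$ then $\phi^{-1}(c+1)\le c$, and so
$\Phi_{g,h}(c+1)\ge\phi(c)-c-1$. Thus the positive part of $\phi_{g,h}(c)-c$
has average at most $1+e_n$. By (\ref{drift}),
$$\E_n\,|\phi_{g,h}(c)-c|\le2+2e_n.$$
For each $c\in\R$ we can therefore find $g_c\in D$ such that the leaf $u_c$
with $u_c(g_c)=c$ satisfies
$$\int|u_c(g_ch)-c|\,\kappa_n(h)\,dh\le2+2e_n.$$
Then $\int_{\Omega W}|u_c-c|\le(2+2e_n)/\epsilon$. By (\ref{mean}) we get
$|u_c-c|\le C$ on $\Omega$, where $C$ is independent of $c$.

Now let $u$ be any leaf, let $g\in D$, and put $c=u(g)$. The inequalities
$u_{c-C-1}<u<u_{c+C+1}$ hold at $g$, and hence everywhere. So
$|u-c|\le2C+1$ on $\Omega$. The last statement follows by
$\Gamma$-invariance.
\end{proof}

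\section{Comparing height functions II}

Let $F_1$ and $F_2$ be height functions for the same action. Then
$F=F_1+F_2$ is a height function too. Let $L$ be a constant as in Proposition
\ref{steps} for both $F$ and $F_1$. We claim that
\begin{equation}\label{lip}
|F_1(z)-F_1(z')|\le|F(z)-F(z')|+2L\qquad\mbox{for all }z,z'\in G\times\R.
\end{equation}
By invariance we may take $z=(g,t)$ and $z'=(g',t')$ with $g,g'\in D$.
Replacing $g'$ by $g$ changes $F$ and $F_1$ by at most $L$. When $g'=g$ the
inequality holds without the term $2L$, since $F_1$ and $F-F_1$ are both
non-decreasing in $t$. This proves the claim.

Given $z=(g,t)$, let $Z_n=(g_n,t)$, where $g_n$ is the random walk from $g$
used in Section 4. Both $F(Z_n)$ and $F_1(Z_n)$ are martingales with
increments at most $L$. Define the {\em layers}
$$Y_c=\{z\in G\times\R\mid|F(z)-c|\le L\}.$$

\begin{lemma}\label{recurrent}
Almost surely, the sequence $Z_n$ visits every layer.
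\end{lemma}

\begin{proof}
A martingale with bounded increments almost surely either converges to a
finite limit, or has $\limsup=+\infty$ and $\liminf=-\infty$ (see
\cite{Du}). In the second case $Z_n$ visits every layer. So it suffices to
show that $F(Z_n)$ is almost surely unbounded.

By Theorem \ref{height}(2) and Proposition \ref{steps}, each set
$\{|F|\le r\}$ is contained in $\Gamma\cdot(D\times J)$ for some compact
interval $J$. Choose $\gamma\in\Gamma$ with $\gamma J\cap J=\emptyset$, and
choose $m$ with $\kappa_m>0$ on $\overline D{}^{-1}\gamma^{-1}\overline D$.
From any point of $D\times J$, the walk is in $\gamma^{-1}D\times J$ after $m$
steps with probability bounded away from zero. This set is disjoint from
$\Gamma\cdot(D\times J)$. So the walk almost surely leaves $\{|F|\le r\}$.
\end{proof}

In particular, every layer is non-empty.

\begin{lemma}\label{linear}
There is a constant $a$ such that $F_1-aF$ is bounded.
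\end{lemma}

\begin{proof}
For an integer $N\ge2L$, choose points $z_N^\pm\in Y_{\pm N}$. Let $\ell_N$ be
the affine function with $\ell_N(\pm N)=F_1(z_N^\pm)$. By (\ref{lip}) its slope
has absolute value at most $2$. Using (\ref{lip}) again, we find that
$$|F_1-\ell_N\circ F|\le6L\qquad\mbox{on }Y_N\cup Y_{-N}.$$
Start the walk at a point $z$ with $|F(z)|<N$, and stop it when
$|F(Z_n)|\ge N$ for the first time. It then lies in $Y_N\cup Y_{-N}$. Up to
this time the martingale $F_1(Z_n)-\ell_N(F(Z_n))$ is bounded, so optional
stopping gives
$$|F_1(z)-\ell_N(F(z))|\le6L.$$
Applying this at one fixed point $z$, we see that the constant terms of the
$\ell_N$ are bounded. So a subsequence of the $\ell_N$ converges to an affine
function $\ell$, and $|F_1-\ell\circ F|\le6L$ everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{height}(3)]
Let $w=F_1-aF$ be the bounded function just found, and let $b=\sup w$. Stopping
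the walk at its first visit to $Y_0$ shows that $w(z)\le\sup_{Y_0}w$ for every
$z$. So there are points $(y_k,t_k)$, with $y_k\in D$ and $t_k$ bounded, at
which $w$ tends to $b$. After passing to a subsequence, $y_k$ converges to some
$y$, and $t_k$ converges monotonically to some $t_0$.

The functions $w(\cdot,t_k)$ then converge to $w_0$, where $w_0$ is either
$w(\cdot,t_0)$ or $w(\cdot,t_0-)$. By Lemma \ref{basic} they are locally
equicontinuous, so $w_0(y)=b$. Since $w_0$ is harmonic and at most $b$, it is
identically $b$. By invariance, for each $s$ in the orbit of $t_0$, one of
$w(\cdot,s)$ and $w(\cdot,s-)$ is identically $b$.

Now suppose that the action is minimal. Every $t$ is the limit of a strictly
decreasing sequence in this orbit, so right continuity gives $w\equiv b$. Thus
$(1-a)F_1=aF_2+b$. Both $F_1$ and $F_2$ tend to $+\infty$ with $t$, which forces
$0<a<1$. Hence $F_2$ is an increasing affine function of $F_1$.
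\end{proof}

\section{Commensurability of actions}

Let $G$ be a connected non-compact simple Lie group with trivial centre, for
example $\mbox{\rm Isom}^+(\H^n)$ with $n\ge2$, and let $\Gamma$ be a cocompact
lattice. By the theorem of Margulis \cite{Ma}, $\comm(\Gamma)$ is discrete
exactly when $\Gamma$ is non-arithmetic. We finish by showing that the
arithmetic exception disappears once an action on the line is taken into
account.

For an action $\rho$ of $\Gamma$ on the line, let $\widehat C$ be the group of
pairs $(\delta,f)$, where $\delta\in\comm(\Gamma)$ and $f$ is an increasing
homeomorphism of $\R$, such that
$$\rho(\delta\gamma\delta^{-1})=f\rho(\gamma)f^{-1}$$
for all $\gamma$ in some finite index subgroup of
$\Gamma\cap\delta^{-1}\Gamma\delta$. Define the {\em commensurator of $\rho$}
to be the projection $\comm(\rho)$ of $\widehat C$ to $G$. It contains
$\Gamma$.

\begin{theorem}\label{discrete}
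If $\rho$ is non-trivial then $\comm(\rho)$ is discrete. In particular, every
left-orderable group between $\Gamma$ and $\comm(\Gamma)$ is discrete.
\end{theorem}

\begin{proof}
Embed $\Gamma$ in $\widehat C$ by $\gamma\mapsto(\gamma,\rho(\gamma))$. All its
conjugates in $\widehat C$ are commensurable with it. Let $\Delta$ be the group
which they generate, and let $\pi:\Delta\to G$ be the projection. The second
coordinate gives a non-trivial action of $\Delta$ on the line. Since $G$ is
generated by compact subgroups, Corollary \ref{trivial} shows that
$\pi(\Delta)$ is not dense.

The Lie algebra of the closure of $\pi(\Delta)$ is $\Gamma$-invariant, so it is
an ideal by the Borel density theorem. It is therefore zero, and $\pi(\Delta)$
is a lattice. The normalizer of a lattice in $G$ is discrete, and this
normalizer contains $\comm(\rho)$.

For the last statement, let the left-orderable group act faithfully on the
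line, and let $\rho$ be the restriction to $\Gamma$. (The group is countable,
since $\comm(\Gamma)$ is.) It is then contained in $\comm(\rho)$.
\end{proof}

When $\H^3/\Gamma$ fibres over the circle and $\rho$ is the resulting action by
translations, discreteness is due to Calegari, Sun and Wang \cite{CSW}. Theorem
\ref{discrete} applies equally to the action on the leaf space of any
co-orientable $\R$-covered foliation, and to the action defined by any left
order on $\Gamma$.

\end{document}
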